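\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sa}{\mathsf{a}}
\renewcommand{\sb}{\mathsf{b}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Fundamental solutions and local solvability for subelliptic operators with drift which are not sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L=\dv(a\nabla)+X_0$, where $a$ is a nonnegative matrix and $X_0$ is a drift, which may be needed to make $L$ hypoelliptic. The matrix is not assumed to be a sum of squares of regular vector fields. We suppose that the control distance satisfies $d(x,y)\le\kappa|x-y|^{1/m}$, and that $a\in C^{2m-2,\alpha}$, $X_0\in C^{m-2,\alpha}$. Squares of $C^{m-1,\alpha}$ vector fields may be added. The class contains every smooth operator satisfying the Ole\u{\i}nik--Radkevich condition, as well as nonsmooth H\"ormander's operators. We prove that the control balls are doubling and construct a local fundamental solution, with sharp upper and lower bounds. We deduce local solvability, $L^p$ and Schauder estimates without loss, and a scale invariant Harnack inequality. For smooth coefficients this extends the theory of Fefferman, Phong and S\'anchez-Calle from self-adjoint operators to operators with arbitrary drift.
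\end{abstract}

\tableofcontents

\section{Introduction}

\noindent\textbf{Object and main results}

\noindent A real second order operator with nonnegative characteristic form and no term of order zero can be written as
\begin{equation}\label{L}
L=\dv(a\nabla)+X_0 ,
\end{equation}
where $a(x)$ is a nonnegative symmetric $n\times n$ matrix and $X_0$ is a vector field. H\"ormander's operators \cite{H1} correspond to $a=\sum X_i\otimes X_i$ with smooth $X_i$. Ole\u{\i}nik and Radkevich \cite{OR} extended H\"ormander's theorem to \eqref{L}: if the coefficients are smooth, and the rows of $a$, the drift $X_0$ and their commutators span $\R^n$ at each point, then $L$ is hypoelliptic.

Their class is strictly larger. A smooth nonnegative matrix has a Lipschitz square root \cite{PS}, so $L$ is always built on \emph{nonsmooth} vector fields. But $a$ need not even be comparable to a sum of squares of smooth ones (Example \ref{ex1}), and the iterated commutators of its square root need not exist.

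For H\"ormander's operators, hypoellipticity was followed by a quantitative theory of metric balls, fundamental solutions and a priori estimates. A parallel theory was then built for general $a$ in the self-adjoint case. Our aim is to obtain this theory for all the operators of Ole\u{\i}nik and Radkevich. We also want it for coefficients of limited regularity, as in the work of Bramanti, Brandolini, Manfredini and Pedroni \cite{BBMP}.

Let $d$ be the control distance of $L$, in which subunit vectors have weight one and $X_0$ has weight two. Let $B(x,r)$ be its balls, and let $B^+(x,r)$ be the set of points reached from $x$ at cost $r$ without running backwards along $X_0$. We assume that, for an integer $m\ge2$,
\[
a=A+\sum_{i=1}^qX_i\otimes X_i,\qquad 0\le A\in C^{2m-2,\alpha},\quad X_i\in C^{m-1,\alpha},\quad X_0\in C^{m-2,\alpha},
\]
and that $d(x,y)\le\kappa|x-y|^{1/m}$. No commutator appears in these hypotheses. The role of second derivatives is played by the \emph{admissible} operators $P$. These are $X_0$, the products $Y_1Y_2$ of subunit vector fields, and the operators $\dv(Q\nabla)$ with $-a\le Q\le a$. Our results are local, and for $n\ge3$ they read as follows.

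\begin{enumerate}
\item The balls $B(x,r)$ are doubling (Corollary \ref{doubling}).

\item $L$ has a nonnegative local fundamental solution $\Gamma$. For subunit $Y$ and admissible $P$, with $d=d(x,y)$,
\[
\Gamma(x,y)\le\frac{Cd^2}{|B(x,d)|},\qquad |Y\Gamma(x,y)|\le\frac{Cd}{|B(x,d)|},\qquad |P\Gamma(x,y)|\le\frac{C}{|B(x,d)|}
\]
(Theorems \ref{fund} and \ref{deriv}).

\item $L$ is locally solvable in $L^p$ and in the H\"older spaces $C_d^\beta$ of the distance $d$. For $1<p<\infty$, $0<\beta<\alpha$ and compactly supported $u$,
\[
\|Pu\|_{L^p}\le C(\|Lu\|_{L^p}+\|u\|_{L^p}),\qquad \|Pu\|_{C^\beta_d}\le C(\|Lu\|_{C^\beta_d}+\|u\|_{L^\infty})
\]
(Theorems \ref{solv} and \ref{apriori}). In particular $Lu$ controls $X_0u$ and $\dv(a\nabla u)$ separately.

\item Suppose that $B(y,\eta r)\subset B^+(x,r)$. Then
\[
\Gamma(x,y)\ge c_\eta\frac{r^2}{|B(x,r)|},\qquad u(y)\le C_\eta u(x),
\]
where $u$ is any nonnegative solution of $Lu=0$ in $B(x,C_\eta r)$ (Theorems \ref{lower} and \ref{harnack}). Every $B^+(x,r)$ contains a ball of radius comparable to $r$. The heat operator shows that a restriction to forward points is necessary.
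\end{enumerate}

The order $2m-2$ cannot be lowered (Example \ref{ex2}).

\bigskip
\noindent\textbf{Comparison with earlier work}

\noindent For smooth H\"ormander's operators, the a priori estimates are due to Folland \cite{Fo} and Rothschild--Stein \cite{RS}; see also \cite{BZ}. The estimates on balls and fundamental solutions are due to Nagel--Stein--Wainger \cite{NSW} and S\'anchez-Calle \cite{S1}. These proofs start from a fixed finite family of vector fields and its commutators. So do the scaling maps of \cite{SS} and the recent constructions of fundamental solutions in \cite{BB,PR}. Invariant Harnack inequalities with drift were proved on homogeneous groups in \cite{KL}, and for evolution operators on Carnot groups in \cite{PR}.

For a general smooth matrix, Fefferman and Phong \cite{FP} introduced subunit balls and rescaled them by induction on the dimension. Fefferman and S\'anchez-Calle \cite{FS} estimated the fundamental solution, and Christ \cite{Ch} gave another proof. For $L^p$ estimates and heat kernels see \cite{S2,KS}. In this line of work the balls are determined by the principal part alone. To our knowledge, statements 1--4 are new even for $C^\infty$ coefficients when $a$ is not a sum of squares and the drift takes part in the bracket condition.

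The geometry of nonsmooth H\"ormander's vector fields is studied in \cite{BBP,MM}, and rough self-adjoint operators in \cite{SW}. The paper \cite{BBMP} treats the case $A=0$, under H\"ormander's condition of weighted step $m$. With our regularity assumptions it constructs $\Gamma$ and bounds its first derivatives. Second derivatives and local solvability require there one more derivative of the coefficients, and a priori estimates remain outside the reach of the method. Our theorems remove both restrictions.

\bigskip
\noindent\textbf{Strategy and plan of the paper}

\noindent In \S2 we state the assumptions and the known results that we use.

The main step, in \S3, is to rescale every small ball so that $L$ becomes close to a smooth operator satisfying the bracket condition uniformly. There is no distinguished family of commutators to exponentiate, so we argue by compactness. As in \cite{BBP}, we first replace the coefficients by Taylor polynomials. If a sequence of rescaled operators degenerates, its limit has an invariant leaf. We then blow up transversally to an approximate leaf and show that the dimension of the leaf increases. The Noetherian property of analytic germs keeps all derivatives under control. Stein and Street \cite{StS} use this property in a similar way for analytic families of vector fields.

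In \S4 we apply Levi's method \cite{Le}, following the general scheme of \cite{BBMP}. We use neither lifting nor a model group. The parametrix is a sum over dyadic scales of resolvent powers of regularized operators. These blocks are regular in both variables, which allows us to apply Calder\'on--Zygmund theory in \S5. In \S6 we prove the lower bound and derive Harnack's inequality from it, adapting an idea of Bony \cite{Bo}. The Appendix contains two examples.

\section{Assumptions and some known results}

Let $\Omega\subset\R^n$ be a bounded domain, and let $L$ be as in \eqref{L}, with
\[
a=A+\sum_{i=1}^qX_i\otimes X_i,\qquad q\ge0 .
\]
Vector fields are identified with derivations. The Euclidean ball $\{|\xi|<r\}\subset\R^n$ is denoted by $U_r$.

\begin{definition}
A vector $v$ is \emph{subunit} at $x$ if $(v\cdot\nu)^2\le a(x)\nu\cdot\nu$ for every $\nu\in\R^n$. An absolutely continuous curve $\gamma:[0,1]\to\Omega$ has \emph{size} $r$ if
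\[
\gamma'(t)=r\,v(t)+r^2\theta(t)X_0(\gamma(t))\quad\text{a.e.},
\]
with $v(t)$ subunit at $\gamma(t)$ and $|\theta|\le1$. It is \emph{forward} if moreover $\theta\ge0$. We let $d(x,y)$ be the infimum of the sizes of the curves from $x$ to $y$, and $B(x,r)=\{y:d(x,y)<r\}$. The set of endpoints of the forward curves of size $r$ starting at $x$ is $B^+(x,r)$.
\end{definition}

Concatenating and reversing curves shows that $d$ is a distance.

\medskip
\noindent\textbf{Assumptions A.} There are an integer $m\ge2$ and $\alpha\in(0,1]$, with $\alpha=1$ if $m=2$, such that:
\begin{itemize}
\item[(A1)] $A$ is symmetric and nonnegative, $A\in C^{2m-2,\alpha}$, $X_1,\dots,X_q\in C^{m-1,\alpha}$ and $X_0\in C^{m-2,\alpha}$;
\item[(A2)] each point has a neighborhood in which $d(x,y)\le\kappa|x-y|^{1/m}$ for some $\kappa$.
\end{itemize}

\begin{remark}
The rows of $a$ are bounded multiples of subunit vectors. Suppose that the coefficients are smooth and the Ole\u{\i}nik--Radkevich condition holds with commutators of length at most $s$. By the quantitative form of Chow's theorem \cite{NSW}, Assumptions A then hold with $q=0$ and $m=2s$.

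Next, $\sum X_i^2+X_0$ has the form \eqref{L}, with $A=0$ and drift $X_0-\sum(\dv X_i)X_i$. This change of drift gives an equivalent distance. Under H\"ormander's condition of weighted step $m$, (A2) is proved in \cite{BBP}. So the operators of \cite[Assumptions A]{BBMP} are included.
\end{remark}

\begin{definition}
An operator $P$ is \emph{admissible} if it is one of
\[
X_0,\qquad Y_1Y_2,\qquad \dv(Q\nabla),
\]
where $Y_1,Y_2\in C^{m-1,\alpha}$ are subunit vector fields and $Q\in C^{2m-2,\alpha}$ is symmetric with $-a\le Q\le a$. Dividing $P$ by a constant, we always assume that the norms of $Y_1,Y_2,Q$ are at most $1$.
\end{definition}

Up to constant factors, $X_iX_j$ and $\dv(A\nabla)$ are admissible. The transposes $L^*$ and $P^*$ have bounded coefficients, so $L$ and $P$ act on $L^1_{loc}$ in the sense of distributions. For $0<\beta<1$ we put
\[
\|f\|_{C_d^\beta}=\sup|f|+\sup_{x\ne y}\frac{|f(x)-f(y)|}{d(x,y)^\beta}.
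\]

\noindent\textbf{Reduction to a torus.} Fix $\Omega'\Subset\Omega''\Subset\Omega$ and regard $\Omega$ as a subset of a large flat torus $\T$. Take $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $\overline{\Omega''}$. Take a smooth $\vartheta\ge0$ which vanishes near $\overline{\Omega'}$ and equals $1$ outside $\Omega''$. Multiply all the vector fields by $\chi$ and $Q$ by $\chi^2$, and replace $A$ by $\chi^2A+\vartheta I$.

Near $\overline{\Omega''}$ we have only enlarged $a$, and elsewhere the new operator is elliptic. It therefore satisfies Assumptions A on $\T$. Near $\overline{\Omega'}$ the operators and the small balls are unchanged. From now on we work on $\T$, where
\begin{equation}\label{cont}
c|x-y|\le d(x,y)\le\kappa|x-y|^{1/m}\qquad\text{for all }x,y .
\end{equation}

\noindent\textbf{Dependence of the constants.} The constants depend on $n,q,m,\alpha,\kappa$, the torus, a bound for the norms in (A1), and the parameters in each statement, such as $p,\beta,\eta$. In particular they are uniform for the operators $L+\epsilon\Delta$, $0\le\epsilon\le1$. They are obtained by compactness and are not explicit.

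\medskip
Let $\sa$ be a smooth nonnegative symmetric matrix and $\sb$ a smooth vector field on an open subset of $\R^n$. The \emph{generators} of the pair $(\sa,\sb)$ are $\sa e_1,\dots,\sa e_n$ and $\sb$. The pair satisfies the \emph{bracket condition} of step $s$, with constant $c_0>0$, if at each point some $n$ commutators of the generators, of length at most $s$, have determinant at least $c_0$ in modulus.

\begin{theorem}[{\cite{OR}; see also \cite{K} and \cite[\S22.2]{H2}}]\label{OR}
Let $(\sa,\sb)$ satisfy the bracket condition of step $s$ on $U_2$, and let $\mathcal L=\dv(\sa\nabla)+\sb+\mathsf c$ with $\mathsf c$ real and smooth. There is $\varepsilon_0=\varepsilon_0(s)>0$ such that, for $t\ge-n$, $0<r'<r\le1$ and every distribution $v$,
\[
\|v\|_{H^{t+\varepsilon_0}(U_{r'})}\le C\big(\|\mathcal Lv\|_{H^t(U_r)}+\|v\|_{H^{-n}(U_r)}\big).
\]
\end{theorem}

The proof of this theorem is a finite chain of commutator estimates. Its constant $C$ depends on the coefficients only through $s$, $c_0$ and bounds for finitely many derivatives, and we use it in this uniform form.

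\begin{theorem}[Nagano \cite{N}]\label{nagano}
Let $\mathfrak g$ be a Lie algebra of analytic vector fields near $0$, and let $k=\dim\mathfrak g(0)$. There is a germ of $k$-dimensional analytic submanifold through $0$, called the leaf, to which all the fields of $\mathfrak g$ are tangent.
\end{theorem}

\begin{theorem}[Krener \cite{Kr}]\label{krener}
Let $(\sa,\sb)$ satisfy the bracket condition near $\xi^*$. For every $\epsilon>0$ there are generators $V_1,\dots,V_n$ and $t^*\in(0,\epsilon)^n$ such that the map $t\mapsto e^{t_nV_n}\circ\dots\circ e^{t_1V_1}(\xi^*)$ is nonsingular at $t^*$.
\end{theorem}

\begin{theorem}[Stroock--Varadhan \cite{SV}, Amano \cite{A}]\label{SV}
Let $v\ge0$ be of class $C^2$, with $\dv(\sa\nabla v)+\sb v\le Cv$. Then the zero set of $v$ is invariant under the forward flows of $\pm\sa e_1,\dots,\pm\sa e_n$ and $\sb$.
\end{theorem}

We also use an elementary inequality. If $f\ge0$ is $C^2$ on the segment $[p-h,p+h]$, adding the Taylor expansions of $f(p\pm h)$ gives
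\begin{equation}\label{glaeser}
f(p+h)\le2f(p)+\|D^2f\|_\infty|h|^2 .
\end{equation}

\section{Geometric estimates}

Under a diffeomorphism $\Psi$, vector fields and matrices are pulled back by
\[
\Psi^*\sb=(D\Psi)^{-1}\,\sb\circ\Psi,\qquad \Psi^*\sa=(D\Psi)^{-1}(\sa\circ\Psi)(D\Psi)^{-T}.
\]

\subsection{Blow-up in analytic families}

In this subsection we pass to subsequences without further notice.

\begin{definition}
A sequence $f_j$ of vector valued functions defined near $0\in\R^n$ is \emph{tame} if $f_j(\xi)=F(\xi,\mu_j)$ for large $j$. Here $\mu_j\to\mu_\infty$ in some Euclidean space and $F$ is real analytic near $(0,\mu_\infty)$.
\end{definition}

A tame sequence converges to $f_\infty=F(\cdot,\mu_\infty)$ uniformly on a fixed complex neighborhood of $0$. Polynomials of bounded degree with bounded coefficients are tame. Tameness is preserved by sums, products and derivatives, and by inverting a function with $f_\infty(0)\neq0$. It is also preserved by composing with tame maps which fix $0$, and by solving ordinary differential equations.

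\begin{lemma}\label{divide}
Let $f_j$ be tame.
\begin{itemize}
\item[(a)] If no $f_j$ vanishes identically, there are $c_j>0$ such that $f_j/c_j$ is tame and its limit does not vanish identically.
\item[(b)] If $s_j>0$ and $f_j/s_j$ is uniformly bounded on a fixed neighborhood of $0$, then $f_j/s_j$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
The Taylor coefficients of $F$ with respect to $\xi$ generate an ideal in the ring of analytic germs at $\mu_\infty$. Finitely many of them, $g_1,\dots,g_N$, already generate it. The analytic germs in $(\xi,\mu)$ form a Noetherian local ring. In this ring each component of $F$ belongs to $(g_1,\dots,g_N)+(\xi_1,\dots,\xi_n)^k$ for every $k$. By Krull's intersection theorem,
\[
F(\xi,\mu)=\sum_i g_i(\mu)G_i(\xi,\mu)
\]
with $G_i$ analytic. Put $c_j=\max_i|g_i(\mu_j)|>0$. Taking the bounded numbers $g_i(\mu_j)/c_j$ as new parameters, we see that $f_j/c_j$ is tame. One Taylor coefficient of its limit has modulus $1$. This proves (a).

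In (b) we may assume $f_j\not\equiv0$. Then (a) shows that $c_j/s_j$ is bounded, and we take it as one more parameter.
\end{proof}

A \emph{tame change of variables} is a tame sequence of maps $\Psi_j$, with $\Psi_j(0)=0$, which are diffeomorphisms on a fixed neighborhood of $0$ and for which $\det D\Psi_j/\det D\Psi_j(0)$ is tame. The limit $\Psi_\infty$ may be singular. Such changes of variables can be composed. By Cramer's rule, the pull-back of a tame sequence of vector fields or matrices is a scalar multiple of a tame sequence. By Lemma \ref{divide}(b), \emph{it is tame as soon as it is uniformly bounded near $0$}.

\begin{proposition}\label{blowup}
Let $(\sa_j,\sb_j)$ be tame, with $\sa_j$ positive definite on a fixed neighborhood of $0$. There is a tame change of variables such that $(\Psi_j^*\sa_j,\Psi_j^*\sb_j)$ is tame and its limit satisfies the bracket condition near $0$.
\end{proposition}

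\begin{proof}
Let $k$ be the rank at $0$ of the Lie algebra spanned by the commutators of the generators of $(\sa_\infty,\sb_\infty)$. It suffices to show that, if $k<n$, a tame change of variables increases the rank.

Choose $k$ such commutators which are independent at $0$. Let $V_j^1,\dots,V_j^k$ be the same commutators formed with $(\sa_j,\sb_j)$. Identify $\R^{n-k}$ with a complement of the span of the $V^i_\infty(0)$, and put
\[
\Theta_j(t,y)=\exp\Big(\sum_it_iV^i_j\Big)(0)+y,\qquad (t,y)\in\R^k\times\R^{n-k}.
\]
This sequence is tame and its limit is nonsingular. So we may take $(t,y)$ as coordinates, and write $\sa_j$ and $\sb_j$ in the corresponding blocks. By construction, for small $t$,
\begin{equation}\label{radial}
s\mapsto(st,0),\ 0\le s\le1,\quad\text{is an integral curve of }\sum_it_iV_j^i .
\end{equation}

The functions
\[
F_j(t)=\tr\sa_j^{yy}(t,0)+|\sb_j^y(t,0)|^2
\]
are tame, and $F_j(0)>0$. By Lemma \ref{divide}(a) there are $\sigma_j>0$, necessarily bounded, such that $F_j/\sigma_j^2$ is tame with nonzero limit. By \eqref{glaeser} and the mean value theorem, near $0$ we have
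\[
\tr\sa_j^{yy}(t,\sigma_jy)\le C\sigma_j^2,\qquad |\sb_j^y(t,\sigma_jy)|\le C\sigma_j .
\]
Let $(\hat\sa_j,\hat\sb_j)$ be the pull-back under $(t,y)\mapsto(t,\sigma_jy)$. The field $\hat\sb_j$ and the diagonal of the nonnegative matrix $\hat\sa_j$ are bounded. Hence the new pair is tame, and
\begin{equation}\label{nonzero}
\tr\hat\sa_\infty^{yy}(t,0)+|\hat\sb_\infty^y(t,0)|^2=\lim_j F_j(t)/\sigma_j^2\not\equiv0 .
\end{equation}

Let $\Psi_j(t,y)=\Theta_j(t,\sigma_jy)$, with components $\Psi_j^l$. The original generator $\sa_je_l$ pulls back to $\hat\sa_j\nabla\Psi_j^l$. This is a combination of the new generators with tame coefficients. It follows that the fields $\hat V_j^i=\Psi_j^*V_j^i$ are tame. Their limits are combinations, with analytic coefficients, of commutators of the generators of $(\hat\sa_\infty,\hat\sb_\infty)$. They are therefore tangent to the leaf $S$ of this pair.

Property \eqref{radial} is not affected by the dilation in $y$, and passes to the limit. Thus $S$ contains $\{y=0\}$ near $0$. If $\dim S=k$, then $S=\{y=0\}$ near $0$. The generators would be tangent to $\{y=0\}$, contradicting \eqref{nonzero}. Hence $\dim S>k$.
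\end{proof}

\subsection{Scaling maps}

Fix $\varphi\in C_0^\infty(U_1)$ with integral $1$ and vanishing moments of orders $1,\dots,2m$, and put $\varphi_\delta=\delta^{-n}\varphi(\cdot/\delta)$. For $f=X_0,X_i,Y_1,Y_2,Q$ let $f_\delta=f*\varphi_\delta$. Put
\[
A_\delta=A*\varphi_\delta+C_0\delta^{2m-2+\alpha}I,
\]
with $C_0$ so large that $A_\delta$ is positive definite. Let $a_\delta,L_\delta,P_\delta$ be formed with these coefficients. Then $L_\delta$ is a smooth elliptic operator on $\T$, and by (A1)
\begin{equation}\label{star1}
L_\delta1=P_\delta1=0,\qquad |L_\delta^*1|+|P_\delta^*1|\le C .
\end{equation}

\begin{theorem}\label{chart}
Fix an admissible $P$. For every $x\in\T$ and every small $\delta$ there is a diffeomorphism $\Phi=\Phi_{x,\delta}$ of $U_2$ onto an open subset of $\T$, with $\Phi(0)=x$. Set
\[
J=\frac{\det D\Phi}{\det D\Phi(0)},\qquad \tilde a=\Phi^*(\delta^2a_\delta),\qquad \tilde b=\Phi^*(\delta^2X_{0,\delta}),
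\]
so that $\Phi^*(\delta^2L_\delta)=J^{-1}\dv(J\tilde a\nabla)+\tilde b$. The following hold on $U_2$, uniformly in $x$, $\delta$ and $P$.
\begin{itemize}
\item[(i)] $J$, $1/J$, $\tilde a$, $\tilde b$ and the coefficients of $\Phi^*(\delta^2P_\delta)$ are bounded in every $C^k$.
\item[(ii)] The pair $(\tilde a,\tilde b)$ satisfies the bracket condition, with fixed step and constant.
\item[(iii)] The pull-backs of $\delta^2(a-a_\delta)$ and $\delta^2(X_0-X_{0,\delta})$ are $O(\delta^\alpha)$ in $C^{0,\alpha}$. So are the coefficients of $\Phi^*(\delta^2(L-L_\delta))$ and $\Phi^*(\delta^2(P-P_\delta))$.
\item[(iv)] The pull-backs of $\delta^2(a_{2\delta}-a_\delta)$ and $\delta^2(X_{0,2\delta}-X_{0,\delta})$ are $O(\delta^\alpha)$ in every $C^k$.
\end{itemize}
\end{theorem}

The map may depend on $P$, but the kernels constructed later will not.

\begin{proof}
Put $\varepsilon=\delta^{m-1}$ and parametrize a neighborhood of $x$ by $x+\delta z$, $z\in U_1$. In the variable $z$, the fields $\delta X_i$, $\delta Y_l$, $\delta^2X_0$ and the matrices $\delta^2A$, $\delta^2Q$ become
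\[
X_i(x+\delta z),\quad Y_l(x+\delta z),\quad \delta X_0(x+\delta z),\quad A(x+\delta z),\quad Q(x+\delta z).
\]
Let $X_i^\circ,Y_l^\circ,X_0^\circ,A^\circ,Q^\circ$ be their Taylor polynomials at $z=0$, of the degrees allowed by (A1). These have bounded coefficients. The remainders, measured in the respective H\"older norms, are
\begin{equation}\label{taylor}
O(\varepsilon\delta^\alpha)\ \text{ for the vector fields},\qquad O(\varepsilon^2\delta^\alpha)\ \text{ for the matrices}.
\end{equation}
Convolution with $\varphi_\delta$ reproduces these polynomials. So the regularized coefficients, with parameter $\delta$ or $2\delta$, differ from them by \eqref{taylor} in every $C^k(U_1)$. Put $a^\circ=A^\circ+\sum X_i^\circ\otimes X_i^\circ$.

\smallskip
\emph{Claim.} There is $\Lambda$ such that, for $\delta\le1/\Lambda$, there is an analytic diffeomorphism $\Psi$ of $U_2$ into $U_1$, fixing $0$, with two properties.
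\begin{itemize}
\item The functions $\Psi$, $\varepsilon(D\Psi)^{-1}$, $(\det D\Psi/\det D\Psi(0))^{\pm1}$ and the pull-backs of all the above polynomials extend holomorphically to the complex ball of radius $3$, and are bounded there by $\Lambda$.
\item The pair $(\Psi^*a^\circ,\Psi^*X_0^\circ)$ satisfies the bracket condition on $U_2$, of step $\Lambda$ and with constant $1/\Lambda$.
\end{itemize}

The Claim implies the theorem with $\Phi=x+\delta\Psi$. Indeed, all the derivatives of $\Psi$ and $\varepsilon(D\Psi)^{-1}$ are bounded, so the errors \eqref{taylor} pull back to errors $O(\delta^\alpha)$ in the same norms.

Suppose that the Claim fails for $\Lambda=j$, with some operators, point and scale $\delta=\delta_j\le1/j$. We mostly omit the index $j$. Let
\[
a^\sharp=a^\circ+\varepsilon^2\delta^{\alpha/2}I .
\]
By \eqref{taylor}, for large $j$ and $z\in U_1$,
\begin{equation}\label{sharp}
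a^\sharp(z)\ge\tfrac12\varepsilon^2\delta^{\alpha/2}I,\qquad a(x+\delta z)\le2a^\sharp(z).
\end{equation}
Apply Proposition \ref{blowup} to $(a^\sharp,X_0^\circ)$, obtaining $\Psi_j$. By \eqref{taylor} and \eqref{sharp}, each of
\[
X_i^\circ\otimes X_i^\circ,\qquad Y_l^\circ\otimes Y_l^\circ,\qquad \pm A^\circ,\qquad \pm Q^\circ
\]
is at most $Ca^\sharp$. So the pull-backs of all our polynomials are bounded, and hence tame. For the same reason the pull-backs of the true coefficients $a(x+\delta z)$ and $\delta X_0(x+\delta z)$ are bounded. Therefore a curve of size $\eta\delta$, $\eta\le1$, has speed at most $C\eta$ in the new coordinates, as long as it stays in a fixed neighborhood of $0$.

We now use \eqref{cont} to bound $V_j=\Psi_j^*(\varepsilon e_l)$. By Lemma \ref{divide}(a), $V_j=c_jV_j'$ with $V_j'$ tame and $V'_\infty\not\equiv0$. Suppose that $c_j\to\infty$. Choose $\xi$ near $0$ with $V'_\infty(\xi)\ne0$, and a small $s>0$. Then $\xi_j=e^{sV_j'}(\xi)$ tends to a point different from $\xi$.

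On the other hand, the points of $\T$ corresponding to $\xi$ and $\xi_j$ differ by $s\delta^me_l/c_j$. By \eqref{cont} their distance $d$ is $o(\delta)$, and the speed bound gives $\xi_j\to\xi$. This is a contradiction. So $c_j$ is bounded and $\varepsilon(D\Psi_j)^{-1}$ is tame.

It follows that $\Psi_j^*(\varepsilon^2\delta^{\alpha/2}I)\to0$. Thus $(\Psi_j^*a^\circ,\Psi_j^*X_0^\circ)$ is tame, and its limit satisfies the bracket condition near $0$. After composing $\Psi_j$ with a fixed small dilation, the Claim holds along the subsequence with a fixed $\Lambda$. This contradicts the choice of the sequence.
\end{proof}

\subsection{The balls}

\begin{lemma}\label{balls}
Let $\Phi=\Phi_{x,\delta}$.
\begin{itemize}
\item[(a)] There is $c_1\in(0,1)$ such that, for $\xi\in U_{3/2}$ and $r\le c_1\delta$, every curve of size $r$ starting at $\Phi(\xi)$ stays in $\Phi(\xi+U_{Cr/\delta})\subset\Phi(\xi+U_{1/4})$.
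\item[(b)] For each $\eta\in(0,1]$ there is $\rho>0$ with the following property. If $\delta\le\rho$, $\xi,\xi'\in\overline{U_1}$ and $|\xi-\xi'|\le\rho$, then
\[
B^+(\Phi(\xi),\eta\delta)\cap B^+(\Phi(\xi'),\eta\delta)
\]
contains the image of a Euclidean ball of radius $\rho$ lying in $U_{3/2}$. In particular $d(\Phi(\xi),\Phi(\xi'))\le2\eta\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
By (i) and (iii), $\Phi^*(\delta^2a)$ and $\Phi^*(\delta^2X_0)$ are bounded. This gives (a).

Suppose that (b) fails for $\rho=1/j$. Along a subsequence, $\xi_j$ and $\xi_j'$ tend to the same point $\xi^*$. Also $(\tilde a_j,\tilde b_j)$ converges with all derivatives to a pair satisfying the bracket condition. Let $\Theta(t)$ be the map of Theorem \ref{krener} for this pair.

In the definition of $\Theta$, replace $\xi^*$ by $\xi_j$ or $\xi_j'$. Replace also the generators by those of $(\Phi_j^*(\delta_j^2a),\Phi_j^*(\delta_j^2X_0))$. These fields are Lipschitz, and by (iii) they converge uniformly to the limit generators. So the new maps are continuous and converge to $\Theta$ uniformly near $t^*$. By Brouwer's theorem their images contain a fixed ball around $\Theta(t^*)$.

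These images are reached by forward curves of size at most $C\sqrt\epsilon\,\delta_j$, with $\epsilon$ as in Theorem \ref{krener}. For small $\epsilon$ this is a contradiction.
\end{proof}

\begin{corollary}\label{doubling}
There are $D$ and $\eta_0>0$ such that, for $0<r'\le r\le1$,
\begin{equation}\label{vol}
c\Big(\frac r{r'}\Big)^n\le\frac{|B(x,r)|}{|B(x,r')|}\le C\Big(\frac r{r'}\Big)^D .
\end{equation}
For small $\delta$, the set $B^+(x,\delta)$ contains a ball of radius $\eta_0\delta$, and
\begin{equation}\label{size}
\Phi_{x,\delta}(\overline{U_1})\subset B(x,C\delta),\qquad |\det D\Phi_{x,\delta}(0)|\simeq|B(x,\delta)| .
\end{equation}
\end{corollary}

\begin{proof}
Let $\mathcal V=|\det D\Phi_{x,\delta}(0)|$. Part (a) of the lemma gives $|B(x,r)|\le C(r/\delta)^n\mathcal V$ for $r\le c_1\delta$. Part (b) gives $|B(x,c_1\delta/2)|\ge c\mathcal V$. These two bounds imply the doubling property, the second part of \eqref{size}, and \eqref{vol} for small radii. For radii bounded below, the volumes are bounded below by \eqref{cont}.

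The inclusion in \eqref{size} follows by applying (b) a bounded number of times along a segment. The ball in $B^+(x,\delta)$ is given by (b) with $\eta=1$, followed by (a).
\end{proof}

In particular $(\T,d,dx)$ is a space of homogeneous type.

\section{The parametrix method}

We identify operators with their kernels, and juxtaposition denotes composition. Differential operators act on the first variable of a kernel. We write $\Phi_x=\Phi_{x,\delta}$ and
\[
e_\delta(x,y)=\frac{e^{-c\,d(x,y)/\delta}}{|B(x,\delta)|},
\]
where $c>0$ may be decreased finitely many times. By doubling, $e_\delta(y,x)\le Ce_\delta(x,y)$ after such a decrease.

\subsection{Resolvents at one scale}

A \emph{resolvent at scale $\delta$} is an operator
\[
R=(\tau-\delta^2L_{\delta'})^{-1},\qquad \tau\in[\tfrac14,2],\quad \delta'\in\{\delta,2\delta\},
\]
or the transpose of such an operator. For small $\delta$, \eqref{star1} shows that the elliptic operator $R^{-1}$ satisfies $R^{-1}1\ge1/8$. So $R$ exists and preserves positivity.

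\begin{lemma}\label{res}
Let $R$ be a resolvent at scale $\delta$.
\begin{itemize}
\item[(a)] If $c$ is small and $W_y=e^{-c\,d(\cdot,y)/\delta}$, then $RW_y\le CW_y$.
\item[(b)] For $t\ge-n$ and $0<r'<r\le1$,
\[
\|(Rf)\circ\Phi_x\|_{H^{t+\varepsilon_0}(U_{r'})}\le C\big(\|f\circ\Phi_x\|_{H^t(U_r)}+\|(Rf)\circ\Phi_x\|_{L^1(U_r)}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{chart}(i), (ii), (iv), the operator $-J\Phi_x^*(R^{-1})$ satisfies the hypotheses of Theorem \ref{OR} uniformly. This gives (b).

For a small fixed $\sigma>0$, the function $h(\xi)=1-\sigma(1-|\xi|^2)$ satisfies $\Phi_x^*(R^{-1})h\ge0$ in $U_1$, and $h=1$ on $\partial U_1$. By the maximum principle, $v=RW_y$ satisfies
\[
v(x)\le(1-\sigma)\sup_{\Phi_x(U_1)}v+8\sup_{\Phi_x(U_1)}W_y .
\]
Let $S=\max(v/W_y)$. By \eqref{size}, $S\le e^{Cc}((1-\sigma)S+8)$. This bounds $S$ if $c$ is small.
\end{proof}

\begin{lemma}\label{power}
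For each $k$ there is $N_k$ such that the kernel $T$ of a product of $N\ge N_k$ resolvents at scale $\delta$ satisfies
\[
\|T(\Phi_x(\cdot),\Phi_y(\cdot))\|_{C^k(U_{2/3}\times U_{2/3})}\le C_Ne_\delta(x,y).
\]
\end{lemma}

\begin{proof}
Let $T=R_N\cdots R_1$. Let $v_0$ be the Dirac mass at a point $y'\in\Phi_y(U_1)$, and put $v_i=R_iv_{i-1}\ge0$. The indicator function of $\Phi_x(U_1)$ is at most $CW_x$. So Lemma \ref{res}(a), applied to the transposes, shows that $v_i$ has mass at most $CW_x(y)$ on $\Phi_x(U_1)$. By \eqref{size}, $v_i\circ\Phi_x$ has mass at most $Ce_\delta(x,y)$ on $U_1$.

Apply Lemma \ref{res}(b) $N$ times, starting from $t=-n$, on balls shrinking from $U_1$ to $U_{3/4}$. For large $N$, this bounds any prescribed number of derivatives of $T(\Phi_x(\cdot),y')$ by $Ce_\delta(x,y)$. By transposition the same holds in the second variable. After a cutoff, Plancherel's theorem bounds the mixed derivatives in $L^2$, and Sobolev's embedding concludes the proof.
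\end{proof}

From now on we fix $N=2N_{n+4}$.

\begin{lemma}\label{mixed}
Let $\mathcal D=\delta^2(L_{2\delta}-L_\delta)$. Let $T_1,T_2$ be products of resolvents at scale $\delta$, with $N+1$ factors in all. Then $T=T_1\mathcal DT_2$ satisfies
\[
\|T(\Phi_x(\cdot),y)\|_{C^1(U_{1/2})}\le C\delta^\alpha e_\delta(x,y).
\]
\end{lemma}

\begin{proof}
In every chart, the coefficients of $\mathcal D$ and $\mathcal D^*$ are $O(\delta^\alpha)$ with all their derivatives.

Suppose that $T_2$ has at least $N/2$ factors. By Lemma \ref{power}, $f=\mathcal DT_2(\cdot,y)$ satisfies, for every $x$,
\[
\|f\circ\Phi_x\|_{C^{n+2}(U_{2/3})}\le C\delta^\alpha\frac{W_y(x)}{|B(y,\delta)|}.
\]
Each factor of $T_1$ preserves the pointwise bound, by Lemma \ref{res}(a). By Lemma \ref{res}(b) it also preserves the $H^{n+2}$ bound, on a slightly smaller ball. Sobolev's embedding gives the claim.

Otherwise $T_1$ has at least $N/2$ factors. For $|\gamma|\le1$ and $\xi\in U_{1/2}$ let $g=\partial_\xi^\gamma T_1(\Phi_x(\xi),\cdot)$. By Lemma \ref{power}, $|\mathcal D^*g|\le C\delta^\alpha W_x/|B(x,\delta)|$. By Lemma \ref{res}(a) the same bound holds for $T_2^*\mathcal D^*g=\partial_\xi^\gamma T(\Phi_x(\xi),\cdot)$.
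\end{proof}

\subsection{The parametrix and the fundamental solution}

For large $\lambda$ and $k\ge0$ put
\[
\delta_k=2^{-k}\lambda^{-1/2},\qquad H_k=\lambda-L_{\delta_k},\qquad S_k=(1+\delta_k^2H_k)^{-N},
\]
and
\[
E_0=H_0^{-1}S_0,\qquad E_k=N\int_{\delta_k^2}^{4\delta_k^2}(1+tH_k)^{-N-1}\,dt\quad(k\ge1).
\]
The parametrix is $E=\sum_kE_k$. We have $H_0E_0=S_0$. For $k\ge1$ we have $H_kE_k=S_k-S_k'$, where $S_k'=(1+4\delta_k^2H_k)^{-N}$. Therefore
\begin{equation}\label{telescope}
(\lambda-L)\sum_{k\le\ell}E_k=S_\ell-\sum_{k\le\ell}Z_k,\qquad Z_k=(L-L_{\delta_k})E_k+(S_k'-S_{k-1}),
\end{equation}
where the last bracket is absent for $k=0$.

A continuous kernel $T$ is a \emph{block at scale $\delta$} if
\[
|T(x,y)|\le Ce_\delta(x,y),\qquad |T(x,y)-T(x',y)|\le C\Big(\frac{d(x,x')}{\delta}\Big)^\alpha\big(e_\delta(x,y)+e_\delta(x',y)\big).
\]
The second inequality follows from the first unless $d(x,x')<c_1\delta$. In that case it follows from a $C^{0,\alpha}$ bound in the chart $\Phi_x$, by Lemma \ref{balls}(a).

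\begin{proposition}\label{blocks}
Each $E_k$ is a nonnegative $C^2$ kernel, and $E_k1$ is constant. Uniformly in $k$ and $\lambda$, the kernels
\[
\delta_k^{-2}E_k,\qquad PE_k,\qquad \delta_k^{-\alpha}(P-P_{\delta_k})E_k,\qquad \delta_k^{-\alpha}Z_k
\]
are blocks at scale $\delta_k$. Also $|YE_k|\le C\delta_ke_{\delta_k}$ for every subunit vector field $Y$.
\end{proposition}

\begin{proof}
Up to a bounded factor, $\delta_k^{-2}E_k$ is an average of products of $N+1$ resolvents at scale $\delta_k$. So Lemma \ref{power} and Theorem \ref{chart}(i), (iii) give all the assertions, except for the term $S_k'-S_{k-1}$ in $Z_k$. Let $R'=(1+4\delta_k^2H_k)^{-1}$ and $R=(1+4\delta_k^2H_{k-1})^{-1}$. With $\delta=\delta_k$, the resolvent identity gives
\[
S_k'-S_{k-1}=(R')^N-R^N=-4\sum_{l=1}^N(R')^l\,\mathcal D\,R^{N+1-l},
\]
and Lemma \ref{mixed} applies.
\end{proof}

To iterate these bounds we use majorants which are stable under composition. With $d=d(x,y)$ and $\beta\ge0$, let
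\[
\omega_k(x,y)=\frac1{|B(x,\delta_k+d)|}\Big(\frac{\delta_k}{\delta_k+d}\Big)^3,\qquad \psi_\beta=\sum_{k\ge0}\delta_k^\beta\omega_k .
\]
By doubling, $\omega_k$ is comparable to its transpose, $\int\omega_k(x,y)\,dy\le C$, and $(1+d/\delta_k)e_{\delta_k}\le C\omega_k$. As in \cite{BBMP}, the final estimates are expressed through
\[
\phi_\beta(x,y)=\int_{d(x,y)}^1\frac{r^{\beta-1}}{|B(x,r)|}\,dr .
\]
Summing separately over $\delta_k\ge d$ and $\delta_k<d$, and using \eqref{vol}, we find for $d\le1/2$
\begin{equation}\label{phi}
\psi_\beta\le C\phi_\beta\quad(0\le\beta\le2),\qquad \phi_\beta\le C\frac{d^\beta}{|B(x,d)|}\quad(0\le\beta<n).
\end{equation}

\begin{lemma}\label{conv}
As kernels, $\omega_k\omega_l\le C\omega_{\min(k,l)}$. Consequently, for $\beta,\gamma>0$,
\[
\psi_\beta\psi_\gamma\le C\psi_{\beta+\gamma}\le C\delta_0^\gamma\psi_\beta .
\]
\end{lemma}

\begin{proof}
By transposition we may assume $k\le l$. Consider $\int\omega_k(x,z)\omega_l(z,y)\,dz$. If $d(x,y)\le\delta_k$, or if $d(x,z)\ge d(x,y)/2$, then $\omega_k(x,z)\le C\omega_k(x,y)$. In the remaining case $d(z,y)\ge d(x,y)/2\ge\delta_k/2$, so that $\omega_l(z,y)\le C\omega_k(x,y)$. In both cases the other factor has bounded integral. The second assertion follows by summing over the larger index.
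\end{proof}

\begin{theorem}\label{resolvent}
There is $\lambda_0$ such that for $\lambda\ge\lambda_0$ there is a kernel $G=G_\lambda\ge0$, continuous off the diagonal, with
\[
G\le C\psi_2,\qquad |G-E|\le C\delta_0^\alpha\psi_2
\]
and the following properties.
\begin{itemize}
\item[(a)] For $f\in C(\T)$ there are $w_\ell\in C^2(\T)$ such that $w_\ell\to Gf$ and $(\lambda-L)w_\ell\to f$ uniformly.
\item[(b)] For $u\in C^2(\T)$ we have $u=G(\lambda-L)u$.
\end{itemize}
\end{theorem}

\begin{proof}
The kernel $Z=\sum Z_k$ satisfies $|Z|\le C\psi_\alpha$. By Lemma \ref{conv}, $|Z^j|\le C(C\delta_0^\alpha)^{j-1}\psi_\alpha$. So for large $\lambda$ the Levi series $\Xi=\sum_{j\ge1}Z^j$ converges, and $|\Xi|\le C\psi_\alpha$. We define
\[
G=E(I+\Xi).
\]
The bounds follow from Lemma \ref{conv}. On each set $\{d\ge\eta\}$ the $\omega_k$ are bounded uniformly in $k$. So the expansion of $G$ into products of blocks converges uniformly there, and $G$ is continuous off the diagonal.

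If $f$ is continuous, so is $g=(I+\Xi)f$, and $g-Zg=f$. Put $w_\ell=\sum_{k\le\ell}E_kg$. Since $0\le S_\ell\le Ce_{\delta_\ell}$ and $S_\ell1\to1$, we have $S_\ell g\to g$ uniformly. Now (a) follows from \eqref{telescope}.

For $v\in C^2(\T)$, evaluating at a minimum point gives $\lambda\min v\ge\min(\lambda-L)v$. Applied to $w_\ell$, this shows that $G\ge0$. Applied to $\pm(u-w_\ell)$, with $f=(\lambda-L)u$, it gives (b).
\end{proof}

By (b), $\lambda G_\lambda1=1$. By (a) and (b),
\begin{equation}\label{resid}
G_\mu=G_\lambda+(\lambda-\mu)G_\lambda G_\mu\qquad(\lambda_0\le\mu\le\lambda).
\end{equation}

\begin{theorem}[Existence of the fundamental solution]\label{fund}
There is $r_1>0$ with the following property. For every ball $\mathcal U=B(x_0,r_1)$ there is a kernel $\Gamma$ on $\T\times\T$, continuous off the diagonal, such that
\[
\int\Gamma(x,y)L^*\zeta(x)\,dx=-\zeta(y)\qquad\text{for all }\zeta\in C_0^\infty(\mathcal U),\ y\in\T,
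\]
and $0\le G_{\lambda_0}\le\Gamma\le C\psi_2$, where $\psi_2$ is formed with $\lambda_0$. In particular $\Gamma\le C\phi_2$ on $\mathcal U\times\mathcal U$.
\end{theorem}

\begin{proof}
Fix $\lambda=\lambda_0$, and let $G\le C_1\psi_2$. Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ on $\mathcal U$, acting by multiplication. Expand the kernel $\psi_2\chi\psi_2$ into the terms $\delta_k^2\delta_l^2\,\omega_k\chi\omega_l$. Those with $\max(k,l)>\ell$ add up to at most $C\delta_\ell^2\psi_2$. The others add up to at most $C_\ell|\operatorname{supp}\chi|$, while $\psi_2\ge c>0$ on $\T\times\T$. Choosing $\ell$ large and then the support small, we get $\lambda C_1\psi_2\chi\psi_2\le\frac12\psi_2$. Hence
\[
\Gamma=\sum_{j\ge0}G(\lambda\chi G)^j=G(I+\lambda\chi\Gamma)
\]
converges, is continuous off the diagonal, and satisfies the stated bounds.

For continuous $f$, Theorem \ref{resolvent}(a) gives $L\Gamma f=-f+\lambda(1-\chi)\Gamma f$ in the sense of distributions. This is the required identity for almost every $y$. Both of its sides are continuous in $y$, since the functions $\Gamma(\cdot,y)$ are uniformly integrable.
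\end{proof}

\section{Further regularity of the fundamental solution and local solvability}

In this section $\lambda=\lambda_0$, unless we say otherwise. Put $I+\Xi'=(I+\Xi)(I+\lambda\chi\Gamma)$ and $Z'=Z+\lambda\chi E$. Then
\begin{equation}\label{repr}
\Gamma=E(I+\Xi'),\qquad \Xi'=Z'(I+\Xi'),\qquad |\Xi'|\le C\psi_\alpha .
\end{equation}
Moreover $Z'=\sum Z_k'$, where $Z_k'=Z_k+\lambda\chi E_k$ and $\delta_k^{-\alpha}Z_k'$ is a block at scale $\delta_k$.

\begin{theorem}[Derivatives of the fundamental solution]\label{deriv}
Let $Y$ be a Lipschitz subunit vector field and let $P$ be admissible. Away from $y$, the distributions $Y\Gamma(\cdot,y)$ and $P\Gamma(\cdot,y)$ are functions. For $x,y\in\mathcal U$,
\[
|Y\Gamma(x,y)|\le C\phi_1(x,y),\qquad |P\Gamma(x,y)|\le C\phi_0(x,y).
\]
\end{theorem}

\begin{proof}
By \eqref{repr}, $\Gamma(\cdot,y)$ is the sum in $L^1$ of the $C^2$ functions $E_k(I+\Xi')(\cdot,y)$. We differentiate termwise. Proposition \ref{blocks} and Lemma \ref{conv} give $|Y\Gamma|\le C\psi_1$ at once.

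For $P$, we write the $k$th term as $PE_k+PE_kZ'(I+\Xi')$. We have $\sum|PE_k|\le C\psi_0$, and we claim that
\begin{equation}\label{cancel}
|PE_kZ_l'|\le C\delta_{\max(k,l)}^\alpha\,\omega_{\min(k,l)} .
\end{equation}
For $k\le l$ this is Lemma \ref{conv}. For $k>l$ we use $PE_k1=0$ to write
\[
PE_kZ_l'(x,y)=\int PE_k(x,z)\,[Z_l'(z,y)-Z_l'(x,y)]\,dz .
\]
The bracket is at most $Cd(x,z)^\alpha(\omega_l(z,y)+\omega_l(x,y))$ in modulus, and $|PE_k(x,z)|\,d(x,z)^\alpha\le C\delta_k^\alpha\omega_k(x,z)$. So \eqref{cancel} follows from Lemma \ref{conv}.

Summing \eqref{cancel} gives $\sum_k|PE_kZ'|\le C\psi_\alpha$. Hence the differentiated series converges absolutely, in $L^1_{loc}$ away from $y$, and is bounded by $C\psi_0$. We conclude by \eqref{phi}.
\end{proof}

\begin{proposition}\label{CZ}
Let $P$ be admissible, $1<p<\infty$ and $0<\beta<\alpha$. Then $PE$ is bounded on $L^p$ and on $C_d^\beta$. The operators $E$, $Z$ and $Z'$ map $L^\infty$ boundedly into $C_d^\beta$.
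\end{proposition}

\begin{proof}
Suppose that $|h_k|\le\delta_k^\beta$ and $|h_k(x)-h_k(x')|\le\delta_k^\beta(d(x,x')/\delta_k)^\alpha$. Splitting the sum where $\delta_k\simeq d(x,x')$ shows that $\|\sum h_k\|_{C_d^\beta}\le C$. Up to a constant, these bounds hold for $E_kg$, $Z_kg$ and $Z_k'g$ when $g$ is bounded. They also hold for $PE_kg$ when $g\in C_d^\beta$, because $PE_k1=0$ allows us to replace $g$ by $g-g(x)$. This proves the H\"older statements.

For $L^p$, note that $\sum|(P-P_{\delta_k})E_k|\le C\psi_\alpha$, which is a bounded operator by Schur's test. It remains to consider $T_k=P_{\delta_k}E_k$. By Lemma \ref{power}, both $T_k$ and $T_k^*$ satisfy the block estimates at scale $\delta_k$, with exponent $1$ in place of $\alpha$. By \eqref{star1},
\[
T_k1=0,\qquad |T_k^*1|=|E_k^*P_{\delta_k}^*1|\le C\delta_k^2 .
\]
The computation that gave \eqref{cancel} now yields
\[
|T_kT_l^*|+|T_k^*T_l|\le C2^{-|k-l|}\omega_{\min(k,l)} .
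\]
By Schur's test and the Cotlar--Stein lemma, the partial sums of $\sum T_k$ are uniformly bounded on $L^2$.

Next, with $h=d(y,y')$,
\[
\int_{d(x,y)>2h}|T_k(x,y)-T_k(x,y')|\,dx\le C\min\Big(\frac h{\delta_k},\frac{\delta_k}h\Big),
\]
and the same holds for $T_k^*$. The sum over $k$ is bounded. By the Calder\'on--Zygmund theorem on spaces of homogeneous type \cite{CW}, the partial sums are uniformly bounded on $L^p$. Since $\sum_{k\le\ell}E_kg\to Eg$ in $L^p$, the distribution $PEg$ belongs to $L^p$ and obeys the same bound.
\end{proof}

\begin{theorem}[Local solvability]\label{solv}
Let $1<p<\infty$ and $0<\beta<\alpha$. For $f\in L^p(\T)$, the function $w=-\Gamma f$ solves $Lw=f$ in $\mathcal U$. For every admissible $P$,
\[
\|w\|_{L^p}+\|Pw\|_{L^p}\le C\|f\|_{L^p},\qquad \|w\|_{C_d^\beta}+\|Pw\|_{C_d^\beta}\le C\|f\|_{C_d^\beta},
\]
the second estimate holding when $f\in C_d^\beta(\T)$.
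\end{theorem}

\begin{proof}
The equation follows from Theorem \ref{fund} and Fubini's theorem. By \eqref{repr}, $w=-Eg$ with $g=(I+\Xi')f=f+Z'g$. Schur's test gives $\|g\|_{L^p}\le C\|f\|_{L^p}$, also for $p=\infty$. Proposition \ref{CZ} then gives $\|g\|_{C_d^\beta}\le C\|f\|_{C_d^\beta}$, and the estimates for $w$.
\end{proof}

Data given only on $\mathcal U$ can be extended to $\T$, by zero in $L^p$ and by McShane's formula in $C_d^\beta$. So the theorem applies to them too.

\begin{theorem}[A priori estimates]\label{apriori}
Let $P$ be admissible, $1<p<\infty$ and $0<\beta<\alpha$. For $u\in C^2(\T)$,
\[
\|Pu\|_{L^p}\le C(\|Lu\|_{L^p}+\|u\|_{L^p}),\qquad \|Pu\|_{C_d^\beta}\le C(\|Lu\|_{C_d^\beta}+\|u\|_{L^\infty}).
\]
If $O'\Subset O$ are open sets and $u\in C^2(O)$, then
\[
\|Pu\|_{L^p(O')}\le C(\|Lu\|_{L^p(O)}+\|u\|_{L^p(O)}).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{resolvent}(b), $u=Eg$ with $g=(I+\Xi)f=f+Zg$ and $f=(\lambda-L)u$. Proposition \ref{CZ} gives $\|u\|_{C^\beta_d}\le C\|f\|_{L^\infty}$, and then the first two estimates.

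Let $|\nabla_au|=(a\nabla u\cdot\nabla u)^{1/2}$. The same representation holds for every $\lambda\ge\lambda_0$, and $\int\psi_1\le C\lambda^{-1/2}$. Hence
\[
\big\||\nabla_au|\big\|_{L^p}\le C\lambda^{-1/2}\|(\lambda-L)u\|_{L^p}.
\]
Let $F(\rho)$ be the $L^p$ norm of $|\nabla_au|$ on a Euclidean ball of radius $\rho$ in $O$, with fixed center. Apply the last estimate to $\zeta u$, where $\zeta$ is a cutoff between the radii $\rho$ and $\rho+h$. Taking $\lambda$ a large multiple of $h^{-2}$, we obtain
\[
F(\rho)\le\tfrac14F(\rho+h)+Ch^{-1}(\|Lu\|_{L^p(O)}+\|u\|_{L^p(O)}).
\]
Iterating with $h=2^{-j}h_0$ bounds $|\nabla_au|$ in $L^p_{loc}(O)$. The interior estimate now follows by applying the global one to $\zeta u$.
\end{proof}

\begin{corollary}
Let $L$ have smooth coefficients and satisfy the Ole\u{\i}nik--Radkevich condition. Let $u$ be a distribution such that $Lu$ is locally in $L^p$, $1<p<\infty$, or locally in $C_d^\beta$, $0<\beta<1$. Then the same is true of $Pu$ for every admissible $P$.
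\end{corollary}

\begin{proof}
Here we may take $\alpha=1$. Subtract from $u$ the local solution given by Theorem \ref{solv}. The difference is smooth by hypoellipticity.
\end{proof}

\section{Lower bounds and Harnack's inequality}

\begin{theorem}[Lower bound]\label{lower}
For each $\eta\in(0,1)$ there are $c_\eta,r_0>0$ with the following property. Let $r\le r_0$, $y\ne x$ and $B(y,\eta r)\subset B^+(x,r)$. Then, with $\mu=c_1^2/(8r^2)$,
\[
\Gamma(x,y)\ge G_\mu(x,y)\ge c_\eta\frac{r^2}{|B(x,r)|}.
\]
\end{theorem}

\begin{proof}
The first inequality follows from \eqref{resid} and $\Gamma\ge G_{\lambda_0}$. For the second, put $\delta=2r/c_1$ and $\lambda=\delta^{-2}=2\mu$, so that $\delta_0=\delta$. Fix an integer $M>D/2$ and let
\[
T=(\lambda E_0)^M=(1-\delta^2L_\delta)^{-M}(2-\delta^2L_\delta)^{-NM}.
\]
Iterating \eqref{resid} gives $G_\mu\ge\mu^{M-1}G_\lambda^M$. By Theorem \ref{resolvent}, Lemma \ref{conv} and the positivity of the $E_k$,
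\[
(\lambda G_\lambda)^M\ge(\lambda E)^M-C\delta^\alpha\lambda^M\psi_{2M}\ge T-\frac{C\delta^\alpha}{|B(x,\delta)|}.
\]
In the last step we used \eqref{vol} and $2M>D$. It therefore suffices to prove that $T(x,y)\ge c/|B(x,\delta)|$ for small $r$.

Suppose that this fails along a sequence with $r_j\to0$. With $\Phi=\Phi_{x,\delta}$, put
\[
v_j(\xi)=|\det D\Phi(0)|\,T(\Phi(\xi),y),\qquad \xi_j=\Phi^{-1}(y)\in U_{1/4}.
\]
By Lemma \ref{power} we may assume that $v_j\to v\ge0$ in $C^2(U_{2/3})$, with $v(0)=0$. We may also assume that $\xi_j\to\xi^*$, and that $J_j,\tilde a_j,\tilde b_j$ converge with all derivatives. Then $\mathcal L_j=\Phi^*(\delta^2L_\delta)$ converges to an operator $\mathcal L_\infty$. Since $(1-\mathcal L_j)v_j\ge0$, we have $\mathcal L_\infty v\le v$. So Theorem \ref{SV} applies to the zero set $F$ of $v$ and to the pair $(J_\infty\tilde a_\infty,J_\infty\tilde b_\infty)$.

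Let $\xi\in U_{1/4}\setminus F$, let $p$ be a nearest point of $F$, and put $\nu=(\xi-p)/|\xi-p|$. The invariance of $F$ gives $\tilde a_\infty(p)\nu=0$ and $\tilde b_\infty(p)\cdot\nu\le0$. By \eqref{glaeser},
\[
\tilde a_\infty(\xi)\nu\cdot\nu\le C|\xi-p|^2,\qquad \tilde b_\infty(\xi)\cdot\nu\le C|\xi-p| .
\]
Consider a forward curve of size $r_j$ starting at $x$, and let $\xi(t)$ be its expression in the chart. It stays in $U_{1/4}$. By the last two inequalities and Theorem \ref{chart}(iii),
\[
\frac d{dt}\dist(\xi(t),F)\le C\dist(\xi(t),F)+o(1)\qquad(j\to\infty),
\]
uniformly over all such curves. Since $0\in F$, Gronwall's lemma shows that $\Phi^{-1}(B^+(x,r_j))$ lies within distance $o(1)$ of $F$. By the hypothesis and Lemma \ref{balls}(b), this set contains a ball of fixed radius around $\xi_j$. Hence $v=0$ near $\xi^*$.

However, $(1-\mathcal L_j)^M(2-\mathcal L_j)^{NM}v_j$ is the Dirac mass at $\xi_j$, divided by $J_j(\xi_j)$. Passing to the limit in the sense of distributions near $\xi^*$ gives a contradiction.
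\end{proof}

We call a continuous function $u$ a \emph{solution} of $Lu=0$ if it is a viscosity solution. That is, for $w\in C^2$ we have $Lw\le0$ at each local maximum of $w-u$, and $Lw\ge0$ at each local minimum. All $C^2$ solutions are included.

\begin{lemma}\label{comparison}
Let $O$ be open, and let $u\in C(\overline O)$ be a solution in $O$. Let $f\in C(\T)$, $\lambda\ge\lambda_0$ and $h\ge0$. If $f\le\lambda u$ in $O$ and $G_\lambda f\le u+h$ on $\partial O$, then $G_\lambda f\le u+h$ in $O$.
\end{lemma}

\begin{proof}
Otherwise let $w_\ell$ be as in Theorem \ref{resolvent}(a). For large $\ell$, the function $w_\ell-u$ has an interior maximum larger than a fixed $h'>h$. At that point $(\lambda-L)w_\ell\ge\lambda w_\ell\ge f+\lambda h'$. This is impossible for large $\ell$.
\end{proof}

\begin{theorem}[Harnack's inequality]\label{harnack}
For each $\eta\in(0,1)$ there are $C,\Lambda,r_0>0$ with the following property. Let $r\le r_0$, and let $u\ge0$ be a solution of $Lu=0$ in $B(x,2\Lambda r)$. Then
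\[
u(y)\le Cu(x)\qquad\text{whenever }B(y,\eta r)\subset B^+(x,r).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: $u(x)$ controls an average of $u$.} Let $\rho=\eta r/4$. Let $0\le\zeta\le1$ be continuous, equal to $1$ on $B(y,\rho)$ and supported in $B(y,2\rho)$. Put $\mathcal I=|B(x,r)|^{-1}\int\zeta u$ and $f=\mu\zeta u$, with $\mu$ as in Theorem \ref{lower}. That theorem, applied with $\eta/2$, gives $G_\mu f(x)\ge c\,\mathcal I$.

On the boundary of $B(x,\Lambda r)$, the bound $G_\mu\le C\psi_2$ gives $G_\mu f\le C\Lambda^{-3}\mathcal I$. Choosing $\Lambda$ large and applying Lemma \ref{comparison}, we get $\mathcal I\le Cu(x)$.

\emph{Step 2: a mean value inequality.} Let $B=B(z,s)\subset B(y,\rho)$ and $S=\sup_Bu$. We claim that, for every $\epsilon>0$,
\begin{equation}\label{mean}
u(z)\le\epsilon S+\frac{C_\epsilon}{|B|}\int_Bu .
\end{equation}
Let $\lambda=(\sigma s)^{-2}$ with $\sigma$ small. Let $0\le\zeta'\le1$ be continuous, equal to $1$ on $B(z,s/4)$ and supported in $B(z,s/2)$. Put
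\[
f=\lambda\big(\zeta'u+2S(1-\zeta')\big),
\]
so that $f\ge\lambda u$ in $B$. We have $\lambda G_\lambda1=1$. Also, $\lambda G_\lambda(z',\cdot)$ has mass at most $C\sigma^3$ outside $B(z',s/4)$, for every $z'$. So on $\partial B$ we have $G_\lambda f\ge2S(1-C\sigma^3)\ge u$. Lemma \ref{comparison}, applied to $-u$ and $-f$, gives
\[
u(z)\le G_\lambda f(z)\le C\sigma^3S+C\sum_{k\ge0}4^{-k}\int_B\omega_k(z,z')u(z')\,dz' .
\]
The terms with $k>\ell$ add up to at most $C4^{-\ell}S$. The others add up to at most $C_{\ell,\sigma}|B|^{-1}\int_Bu$. This proves \eqref{mean}.

\emph{Step 3: conclusion.} We may assume $u(y)>0$. Let $z$ maximize $(\rho-d(y,z))^Du(z)$ over $\{d(y,z)\le\rho\}$, and put $s=(\rho-d(y,z))/2>0$. Then $S\le2^Du(z)$. Apply \eqref{mean} with $\epsilon=2^{-D-1}$. By \eqref{vol}, we get $u(z)\le C(\rho/s)^D\mathcal I$. Therefore
\[
u(y)\le(2s/\rho)^Du(z)\le C\,\mathcal I\le Cu(x).\qedhere
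\]
\end{proof}

\begin{remark}
By Corollary \ref{doubling}, the hypothesis $B(y,\eta r)\subset B^+(x,r)$ can be met for every $x$, every small $r$ and every $\eta\le\eta_0$. If $X_0\equiv0$, then $B(x,r)\subset B^+(x,r)$. In that case we obtain the usual Harnack inequality on balls, and $\Gamma\simeq d^2/|B(x,d)|$ near the diagonal when $n\ge3$.
\end{remark}

\section{Appendix. Examples}

\begin{example}[A Kolmogorov operator which is not a sum of squares]\label{ex1}
Let
\[
\mathcal M(x)=x_1^4x_2^2+x_1^2x_2^4+x_3^6-3x_1^2x_2^2x_3^2
\]
be Motzkin's form, which is nonnegative by the inequality of arithmetic and geometric means. In $\R^6\ni(x,y,z,t)$ consider
\[
L=\Delta_x+\mathcal M(x)\,\partial_y^2+y\,\partial_z-\partial_t .
\]
The Ole\u{\i}nik--Radkevich condition holds, and the drift is needed to generate $\partial_z$ and $\partial_t$.

Let $g(x)$ be the $\partial_y$ component of a smooth subunit field, restricted to $y=z=t=0$. Then $g^2\le\mathcal M$, so $g=g_3+O(|x|^4)$, where $g_3$ is a cubic form with $g_3^2\le\mathcal M$. The Newton polygon of $\mathcal M$ forces $g_3$ to be a combination of $x_1^2x_2$, $x_1x_2^2$, $x_1x_2x_3$ and $x_3^3$. It also vanishes at the four zeros $(\pm1,\pm1,1)$ of $\mathcal M$, so $g_3=0$. Thus $a$ is not comparable near $0$ to any sum of squares of smooth vector fields.

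The operator is homogeneous when $x,y,z,t$ have weights $1,4,6,2$. Hence $|B(0,r)|=cr^{15}$, and our results give $\Gamma(0,\cdot)\le Cd(0,\cdot)^{-13}$. This order is attained at forward points at every small scale.
\end{example}

\begin{example}[The order $2m-2$ cannot be lowered]\label{ex2}
Let $1<s<2m-2$. Choose $1<\theta<(2m-2)/s$, and then an integer $k$ with $\theta(k-2)>k$. Let $\varphi_0,\varphi_1\in C_0^\infty(\R^k)$ be nonnegative, with $\varphi_0(0)=1$ and $\varphi_1=1$ on the support of $\varphi_0$. On the unit torus of dimension $k+1$ consider $L=\Delta_x+f(x)\partial_y^2$, where
\[
f(x)=\sum_{j\ge j_0}2^{-j(2m-2)}\sum_{z\in2^{-j}\mathbb Z^k}\varphi_0\big(2^{j\theta}(x-z)\big).
\]
Then $f\in C^s$. Moving to a point of $2^{-j}\mathbb Z^k$ and then vertically, we can change $y$ by $2^{-jm}$ at cost $C2^{-j}$. So (A2) holds.

The functions $h_j(x)=\sum_z\varphi_1(2^{j\theta}(x-z))$ satisfy $\|h_j\|_{H^1}^2\le C2^{j(k-\theta(k-2))}$. For large $j_0$, the function $h=(1-\sum_{j\ge j_0}h_j)_+$ is therefore a nonzero element of $H^1$, and it vanishes where $f>0$. The functions $h(x)e^{2\pi ily}$, $l\in\mathbb Z$, are orthogonal and all have the same norm and the same energy. So the self-adjoint operator $L$ does not have compact resolvent.

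Under Assumptions A, on the contrary, $G_\lambda$ is a limit in operator norm of operators with continuous kernels, and is compact on $L^2$. Thus Theorem \ref{resolvent} fails for $A\in C^s$ when the dimension is large.
\end{example}

\end{document}
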